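# A proof of Rodriguez Villegas's conjecture on the Mahler measure of $1+x_1+x_2+x_3+x_4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mahler measure of $1+x_1+x_2+x_3+x_4$ equals $-L'(f,-1)$, where $f$ is a CM newform of weight 3 and level 15. We first write the measure as an absolutely convergent double lattice sum over $\mathbb Q(\sqrt{-15})$. Eight instances of a four-term relation then reduce this sum to a Hecke $L$-value.

## 1. Introduction

The Mahler measure $\mathrm m(P)$ is the mean of $\log|P|$ over the unit torus. Smyth [Sm] proved
$$\mathrm m(1+x_1+x_2)=L'(\chi_{-3},-1),\qquad \mathrm m(1+x_1+x_2+x_3)=\frac{7\zeta(3)}{2\pi^2}.$$
Put $q=e^{2\pi i\tau}$, $\eta_N=\eta(N\tau)$ and
$$f=\eta_3^3\eta_5^3+\eta_1^3\eta_{15}^3=q+q^2-3q^3-3q^4+5q^5-3q^6+\cdots\in S_3(\Gamma_0(15),\chi_{-15}).$$
We prove the next case, which was conjectured by Rodriguez Villegas and recorded in 2003 in [BLRD].

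**Theorem.**
$$\mathrm m(1+x_1+x_2+x_3+x_4)=6\Big(\frac{\sqrt{15}}{2\pi}\Big)^5L(f,4)=-L'(f,-1).$$

The second equality is the functional equation. We denote the left side by $\mu$; numerically, $\mu=0.5444125617\ldots$

**Previous results.** The identity had been checked to several hundred digits (see [SZ]). Borwein, Straub, Wan and Zudilin [BSWZ] found a modular parametrisation of the density of the four-step random walk, which turns $\mu$ into a modular integral [SZ]. Shinder and Vlasenko [SV] expressed $\mu$ through $\zeta(3)$, a Chowla–Selberg period and two double $L$-values of meromorphic modular forms. To my knowledge, neither expression had been connected with $L(f,4)$.

For a different four-variable polynomial, Trieu [Tr] obtained a relation with a weight 3 $L$-value, assuming conjectures of Beilinson and Goncharov. Recent unconditional CM evaluations such as [Zhe] concern three variables and $L$-values at $s=3$. The companion conjecture for $1+x_1+\dots+x_5$ is not treated here.

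The theorem also settles a conjecture of Broadhurst on Bessel moments. Write $B(a,b;n)=\int_0^\infty I_0(t)^aK_0(t)^bt^n\,dt$. Zhou [Zho] proved that the determinant below equals $2\pi^3\mu/(15\sqrt{15})$, so we obtain:

**Corollary.** $\displaystyle B(0,5;1)B(2,3;3)-B(0,5;3)B(2,3;1)=\frac{45}{8\pi^2}L(f,4)$.

**Method.** The strategy loosely resembles Samart's treatment [Sa] of polynomials that vanish on the torus. He identifies a weighted combination of open regulator integrals by differentiating in a parameter. He then moves its pieces by regulator-preserving symmetries until their boundaries cancel, and the closed cycle gives an $L$-value.

Our setting is one dimension higher. Our pieces are lattice sums attached to ideal triangles in hyperbolic 3-space, and the symmetries are linear maps over $\mathbb Q(\sqrt{-15})$. The triangles close up into tetrahedra, whose vertices contribute the $L$-value.

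The kernel $A$ below and its link with Bianchi tessellations come from Goncharov's work on depth two elliptic polylogarithms [Go]. Summing rational-function identities over a lattice is the method of Eisenstein and Sczech [Sc]. The proof uses no theorem from [Sa], [Go] or [Sc], and no machine computation.

## 2. A modular integral

Let $\tau=\frac12+iy$ and $y_0=\sqrt{15}/6$. Put
$$t=-64\Big(\frac{\eta_2\eta_6}{\eta_1\eta_3}\Big)^6=-64q\prod_{n\ge1}(1+q^n)^6(1+q^{3n})^6,\qquad \varpi=\frac{(\eta_1\eta_3)^4}{(\eta_2\eta_6)^2}.$$
Let $p_4$ be the probability density of $|1+x_1+x_2+x_3|$ on the torus. We quote three facts from [BSWZ, §2 and the last two remarks of §4]:

- $p_4$ is real analytic on $(0,2)$;
- $p_4(\sqrt t)=\frac{3y}{2\pi}\sqrt t\,\varpi$ for large $y$;
- $t=1$ at $y=y_0$.

For $y\ge y_0$ we have $|q|<1/50$, and the product shows that $q\,d\log t/dq>0$. So $t$ decreases from $1$ to $0$ on $[y_0,\infty)$. By analyticity, the formula for $p_4$ holds on this whole interval.

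Let $G(\tau)=\sum_{n\ge1} n^3q^n/(1-q^n)$ and
$$E=G(\tau)-G(2\tau)-9G(3\tau)+9G(6\tau)=q+8q^2+19q^3+64q^4+\cdots\in M_4(\Gamma_0(6)).$$
The forms
$$-t\varpi/64=q+2q^2+q^3+4q^4+\cdots,\qquad q\,d\log t/dq=1+6q+6q^2+42q^3+\cdots$$
lie in $M_2(\Gamma_0(6))$. Their product is $E$, since the Sturm bound is 4. Hence $p_4(x)\,dx=96\,yE\,dy$ for $x=\sqrt t$.

Jensen's formula in $x_4$ gives $\mu=\int_1^4p_4(x)\log x\,dx$. Smyth's formula evaluates the same integral over $(0,4)$. Therefore
$$\mu=\frac{7\zeta(3)}{2\pi^2}+48\int_{y_0}^\infty yE\log t\,dy.\tag{1}$$

## 3. The measure as a double lattice sum

### The kernel

Let $\Pi=\{\ell\in\mathbb C^3:\ell_1+\ell_2+\ell_3=0\}$, with coordinates $\ell_2,\ell_3$. Write $z\wedge z'=z\bar z'-\bar zz'$ and define
$$A(\ell)=\frac{\ell_1\wedge\ell_2}{|\ell_1\ell_2\ell_3|^2}=\frac1{\ell_2\ell_3}\wedge\frac1{\ell_3\ell_1},$$
$$H(\ell)=\frac{\partial^2A}{\partial\ell_2\,\partial\ell_3}=\frac{A(\ell)}{\ell_2\ell_3}+\frac{\ell_3-\ell_2}{\ell_1^3\,|\ell_2\ell_3|^2}.\tag{2}$$
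The derivatives are Wirtinger derivatives. We set $H(\ell)=0$ if some $\ell_i=0$, and single lattice sums always omit $0$.

The function $A$ is purely imaginary and alternating in $\ell_1,\ell_2,\ell_3$. The function $H$ is antisymmetric in $\ell_2,\ell_3$, and
$$H(\lambda\ell)=\lambda^{-4}\bar\lambda^{-2}H(\ell),\qquad H(\bar\ell)=\overline{H(\ell)}.$$

By (2), $H$ is a sum of monomials in the $\ell_i,\bar\ell_i$ of total degree $-6$, each of degree at least $-3$ in every pair $(\ell_i,\bar\ell_i)$. The two largest $|\ell_i|$ are comparable, so each monomial is
$$O\big((\min|\ell_i|)^{-3}(\max|\ell_i|)^{-3}\big).\tag{3}$$
Thus all sums of $H$ below converge absolutely.

### The sum

Let $\Lambda=\mathbb Z\tau+\mathbb Z$. For $\lambda=m\tau+n$ put $\epsilon(\lambda)=(-1)^m$ and $\chi(\lambda)=\chi_{-3}(m)$, and let $Q(\lambda)$ be the indicator of $3\mid m$. Write $\epsilon_i=\epsilon(\ell_i)$ and $Q_i=Q(\ell_i)$. Define
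$$\phi_1=\tfrac12(1-\epsilon)(1-9Q),\qquad \phi_2=-\epsilon(1+3Q),$$
$$\theta(\ell)=1+3Q_1-3Q_2-3Q_3+18Q_1Q_2,\qquad \phi(\ell)=(\epsilon_2-\epsilon_3)\,\theta(\ell),$$
$$S=\sum_{\ell\in\Pi\cap\Lambda^3}\phi(\ell)H(\ell),\qquad Z=\sum_{\lambda\in\Lambda}\frac{\phi_1(\lambda)}{\lambda^4\bar\lambda^2}.\tag{4}$$
Both sums are real, because conjugation preserves $\Lambda$ and changes the sign of $m$.

**Lemma 1.** $\displaystyle \frac d{dy}\big(y^3(S-8Z)\big)=-\frac{64\pi^5}3\,yE\log t$.

*Proof.* Since $|d\ell_i/dy|\le|\ell_i|/y$, the bound (3) allows termwise differentiation.

*Step 1: one term.* Put
$$g(z)=|z|^{-2},\qquad h(z)=z^{-2}-\bar z^{-2},\qquad W(z,z')=g(z)h(z')-h(z)g(z').$$
Let $D$ be the derivation with $D\ell_i=\bar\ell_i$ and $D\bar\ell_i=0$. It kills $\ell_1\wedge\ell_2=\ell_2\wedge\ell_3=\ell_3\wedge\ell_1$, so
$$DA=-\sum_{\rm cyc}\frac1{\ell_1^2}\Big(\frac1{\bar\ell_2\ell_3}-\frac1{\ell_2\bar\ell_3}\Big)=\sum_{\rm cyc}\frac{\ell_2^{-2}-\ell_1^{-2}}{|\ell_3|^2}.$$
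We have $y\,d\ell_i/dy=(\ell_i-\bar\ell_i)/2$, and $A$ has total degree $-4$. Hence
$$\frac d{dy}(y^2A)=-\frac y2(D+\bar D)A=\frac y2\sum_{\rm cyc}W(\ell_1,\ell_2).$$

This holds for $\ell_j=\xi_j+iym_j$ with arbitrary real $\xi_j,m_j$. In these coordinates the operator
$$y(\partial_{\ell_2}\partial_{\ell_3}-\partial_{\bar\ell_2}\partial_{\bar\ell_3})=-\tfrac i2(\partial_{\xi_2}\partial_{m_3}+\partial_{m_2}\partial_{\xi_3})$$
commutes with $d/dy$. Applying it gives
$$\frac4{y^2}\frac d{dy}(y^3\operatorname{Re}H)=U(\ell_1,\ell_2)-U(\ell_1,\ell_3)-V(\ell_1,\ell_2)+V(\ell_1,\ell_3)+V(\ell_2,\ell_3),\tag{5}$$
where
$$U=(\partial_z^2-\partial_{\bar z}^2)W=2g(z)h(z)h(z')-6(z^{-4}+\bar z^{-4})g(z'),$$
$$V=(\partial_z\partial_{z'}-\partial_{\bar z}\partial_{\bar z'})W.$$
The function $V$ is antisymmetric, odd in each variable, and $O(|zz'|^{-3})$. In particular $V(z,-z)=0$.

*Step 2: summation.* Multiply (5) by $\phi$, sum over $0<|\ell_i|\le J$, and let $J\to\infty$. Relabel the variables and put $z''=-z-z'$. The summand becomes
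$$2\phi(z,z',z'')\,U(z,z')+\big(\phi(z'',z,z')-2\phi(z,z',z'')\big)V(z,z').$$
Let unprimed functions be evaluated at $z$ and primed ones at $z'$. Checking residues modulo 3 gives
$$\phi(z,z',z'')=\phi_1(z)\phi_2(z')+\tfrac32\chi\chi'\epsilon'(1-\epsilon).\tag{6}$$
Likewise, the part of $\phi(z'',z,z')$ that is odd in $z'$ is $-\frac32\chi\chi'(\epsilon-\epsilon')$.

The odd part of the coefficient of $V$ is therefore $\frac32\chi\chi'(2\epsilon\epsilon'-\epsilon-\epsilon')$. This is symmetric in $z,z'$, so the absolutely convergent $V$-sum vanishes.

In the $U$-sum we may drop the condition $|z+z'|\le J$. The error is at most a constant times
$$\sum_z|z|^{-4}\sum_{J-|z|<|z'|\le J}|z'|^{-2},$$
which tends to $0$, as one sees by splitting at $|z|=\sqrt J$.

Now add and subtract the terms with $z'=-z$. In the resulting sum over a product of discs, the second term of (6) cancels under $z'\mapsto-z'$. The term of $U$ containing $h(z')$ cancels under conjugation of $z'$. For the subtracted terms, $\phi(\lambda,-\lambda,0)=4\phi_1(\lambda)$ and
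$$U(\lambda,-\lambda)=-4|\lambda|^{-2}\big(\lambda^{-4}+\bar\lambda^{-4}+|\lambda|^{-4}\big)=-\frac4{y^2}\frac d{dy}\operatorname{Re}\frac{y^3}{\lambda^4\bar\lambda^2}.$$
We obtain
$$\frac4{y^2}\frac d{dy}\big(y^3(S-8Z)\big)=-24\sum_\lambda\frac{\phi_1(\lambda)}{\lambda^4}\cdot\lim_{J\to\infty}\sum_{|\lambda|\le J}\frac{\phi_2(\lambda)}{|\lambda|^2}.\tag{7}$$

*Step 3: the single sums.* The first sum in (7) is $\frac{16\pi^4}3E$, by the Fourier expansion of the weight 4 Eisenstein series. Kronecker's limit formula and partial summation give
$$\sum_{\substack{\lambda\in\mathbb ZN\tau+\mathbb Z\\|\lambda|\le J}}\frac{Ny}{|\lambda|^2}=2\pi\big(\log J+\gamma-\log(2Ny)-\log|\eta_N|^2\big)+o(1).$$
Combine the cases $N=1,2,3,6$ with signs $+,-,+,-$. This shows that the limit in (7) is $\frac{2\pi}{3y}\log t$, and the lemma follows. ∎

**Lemma 2.** As $y\to\infty$, we have $y^3Z\to0$ and $y^3S\to\frac{14}9\pi^3\zeta(3)$.

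*Proof.* For $k\ge3$, the sum of $|m\tau+n|^{-k}$ over $m\ne0$ and all $n$ is $O(y^{1-k})$. So $Z=O(y^{-5})$. By (3), the terms of $S$ with no real $\ell_i$ contribute $O(y^{-4})$. If $\ell_1$ is real, then $\phi(\ell)=0$.

By antisymmetry, the remaining terms sum to
$$8\sum_{n\ne0}\sum_\lambda\phi_1(\lambda)H(-\lambda-n,\lambda,n).$$
By (2),
$$n^2H(-\lambda-n,\lambda,n)=\frac{\lambda-\bar\lambda}{\lambda|\lambda|^2|\lambda+n|^2}+\frac{\lambda-n}{(\lambda+n)^3|\lambda|^2}.$$
This is $O(|\lambda|^{-4}+|\lambda+n|^{-4})$ uniformly, and it is $|\lambda|^{-4}+O_n(|\lambda|^{-5})$ for fixed $n$. Also $y^3\sum_{n'}|m\tau+n'|^{-4}$ is $O(|m|^{-3})$ and tends to $\pi/(2|m|^3)$. Dominated convergence gives
$$\lim y^3S=8\cdot\frac{\pi^2}3\cdot\pi\Big(1-\frac18\Big)\Big(1-\frac9{27}\Big)\zeta(3)=\frac{14}9\pi^3\zeta(3).\qquad∎$$

Integrate Lemma 1 from $y_0$ to $\infty$ and use Lemma 2 and (1). The $\zeta(3)$ terms cancel, leaving
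$$\mu=\frac{5\sqrt{15}}{32\pi^5}\,(S-8Z)\big|_{y=y_0}.\tag{8}$$
It remains to show that $S-8Z=270\,L(f,4)$ at $y=y_0$.

## 4. Complex multiplication

Put $\rho=\sqrt{-15}$, $\omega=(1+\rho)/2$, $K=\mathbb Q(\rho)$ and $\mathcal O=\mathbb Z[\omega]$. Then $\omega+\bar\omega=1$, $\omega\bar\omega=4$ and $\omega^2=\omega-4$.

From now on $p,q,r$ denote the prime ideals
$$p=(2,\omega),\qquad r=\bar p,\qquad q=(3,1+\omega).$$
They satisfy
$$pr=(2),\quad q^2=(3),\quad p^2=(\omega),\quad pq=(1+\bar\omega),$$
and $(1+\bar\omega)^2=-3\omega$. The class group has order 2 and is generated by $q$.

### Hecke characters

For $s=\pm1$, let $\Psi=\Psi_s$ be the character of fractional ideals with $\Psi((\lambda))=\lambda^{-4}\bar\lambda^{-2}$ and $\Psi(q)=s/27$. Then
$$\Psi(p)=-\frac{s\bar\omega}{16},\qquad\Psi(r)=-\frac{s\omega}{16}.$$
Let $L_s=\sum_{\mathfrak a}\Psi_s(\mathfrak a)$, summed over nonzero integral ideals. It is real, and it is nonzero by its Euler product.

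By Hecke's theorem, $\sum_{\mathfrak a} (N\mathfrak a)^4\Psi_{-1}(\mathfrak a)e^{2\pi i\tau N\mathfrak a}$ lies in $S_3(\Gamma_0(15),\chi_{-15})$. Its first six coefficients are $1,1,-3,-3,5,-3$. The Sturm bound is 6, so it equals $f$. Hence
$$L_{-1}=L(f,4).$$

Suppose $C$ is a function of fractional ideals with $C(\lambda\mathfrak n)=\lambda^{-4}\bar\lambda^{-2}C(\mathfrak n)$. Define its average
$$\langle C\rangle_s=\frac1{2L_s}\sum_{[\mathfrak n]\in{\rm Cl}(K)}\frac{C(\mathfrak n)}{\Psi_s(\mathfrak n)}=\frac{C(\mathcal O)+\frac s{27}C(q^{-1})}{2L_s}.$$
Then
$$\Big\langle\sum_{\lambda\in\mathfrak{bn}}\lambda^{-4}\bar\lambda^{-2}\Big\rangle_s=\Psi(\mathfrak b),\qquad C(q^{-1})=27\big(L_1\langle C\rangle_1-L_{-1}\langle C\rangle_{-1}\big).\tag{9}$$

### Brackets

Fix $s$. For an $\mathcal O$-lattice $M\subset\Pi\cap K^3$, put
$$[M]=\Big\langle\sum_{\ell\in\mathfrak nM}H(\ell)\Big\rangle_s.$$
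Then $[\mathfrak aM]=\Psi(\mathfrak a)[M]$.

Write $(\mathfrak a,\mathfrak b,\mathfrak c)$ for the lattice $\Pi\cap(\mathfrak a\times\mathfrak b\times\mathfrak c)$ and $[\mathfrak a,\mathfrak b,\mathfrak c]$ for its bracket, with $1$ standing for $\mathcal O$. A star denotes the sublattice on which $\ell_2\equiv\ell_3\pmod q$. Exchanging the last two entries changes the sign of a bracket. Complex conjugation exchanges $p$ and $r$.

We need the following brackets:
$$\begin{aligned}
x&=[1,p,1],& X&=[1,pq,1],& d&=[1,q,1],\\
a&=[1,p,q],& b&=[p,q,1],& c&=[q,1,p],\\
u&=[1,p,r],& v&=[r,p,1],& w&=[q,p,r],\\
e_1&=[r,p,q],& e_2&=[1,pq,r],& e_3&=[qr,p,1]-[r,pq,1].
\end{aligned}$$
We also use the starred versions $x^*$ and $u^*$. The number $d$ is real, while $u$ and $w$ are purely imaginary.

### The quantity to be computed

On a fractional ideal $\mathfrak n$, let $P,Q,R$ be the indicators of $p\mathfrak n,q\mathfrak n,r\mathfrak n$, and put $\epsilon=(1-2P)(1-2R)$. Formula (4), with $\mathfrak n$ in place of $\Lambda$, then defines $S(\mathfrak n)$ and $Z(\mathfrak n)$.

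At $y=y_0$ we have $\tau=(1+\omega)/3$ and $\Lambda=q^{-1}$, and the two definitions agree. Indeed, $3\mid m$ exactly when $\lambda\in\mathcal O$. Also, $m$ is even exactly when $\lambda\equiv0$ or $1\pmod{2\Lambda}$, that is, when $P(\lambda)=R(\lambda)$.

Since $\phi_1=(P+R-2PR)(1-9Q)$, formula (9) gives
$$\langle Z\rangle_s=\Big(-\frac s{16}-\frac1{32}\Big)\Big(1-\frac s3\Big)=-\frac{5s+1}{96}.\tag{10}$$

For $S$, use the identities
$$\epsilon_2-\epsilon_3=-2(P_2-P_3)(1-R_2-R_3)-2(R_2-R_3)(1-P_2-P_3)$$
and $1-R_2-R_3=R_1-2R_1R_2$. The two displayed terms give conjugate contributions, and $\theta$ is symmetric in $\ell_2,\ell_3$. So $\langle S\rangle_s$ is $-8$ times the real part of $\langle\sum P_2(R_1-2R_1R_2)\theta H\rangle_s$.

The factors $R_1R_2$ and $Q_1Q_2$ multiply the lattice by $r$ and $q$ respectively. Expanding gives $\langle S\rangle_s=-8T$, where
$$T=\operatorname{Re}\Big\{\Big(1+\frac{2s}3\Big)\Big(v+\frac{s\omega}8x\Big)+3(e_3-e_1)-\frac{3s\omega}8(a+c+X)\Big\}.\tag{11}$$

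**Proposition 3.** $T=\frac1{16}$ for $s=1$, and $T=\frac{29}{24}$ for $s=-1$.

This implies the theorem. By (10), it gives $\langle S-8Z\rangle_1=0$ and $\langle S-8Z\rangle_{-1}=-10$. By (9), $(S-8Z)(q^{-1})=270\,L(f,4)$. Then (8) gives
$$\mu=\frac{1350\sqrt{15}}{32\pi^5}L(f,4)=6\Big(\frac{\sqrt{15}}{2\pi}\Big)^5L(f,4).$$

## 5. Relations among the brackets

From now on, $z\equiv z'$ means $z-z'\in\mathbb R$. Thus $\bar z\equiv-z$ and $\omega\equiv\rho/2$. Such congruences will only be multiplied by real numbers. Put
$$\nu=1+2\Psi(r)=1-\frac{s\omega}8.$$

### Distribution relations

Let $\mathfrak l$ be a prime ideal. The $N\mathfrak l+1$ lines in $M/\mathfrak lM$ cover each nonzero point once. So the brackets of the corresponding sublattices sum to $(1+N\mathfrak l\,\Psi(\mathfrak l))[M]$.

Take $\mathfrak l=p$ and $M=(1,q,1)$. This gives
$$X=a-b+\bar\nu d.\tag{D1}$$
Take $\mathfrak l=q$ and $M=(1,p,1)$ or $(1,p,r)$. This gives
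$$x^*=\Big(1+\frac s9\Big)x+c-X-a,\qquad u^*=\Big(1+\frac s9\Big)u-w-e_2+\bar e_2.\tag{D2}$$
Finally take $\mathfrak l=r$ and $M=(1,p,1)$, $(1,p,q)$, $(q,p,1)$, $(1,pq,1)$. The brackets whose middle entry is divisible by $pr$ are real. The first two relations, and the difference of the last two, give
$$u+v\equiv\nu x,\qquad e_1+e_2\equiv\nu a,\qquad e_3\equiv e_2-w-\nu(c+X).\tag{D3}$$

### The tetrahedron relation

Below, $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$. For $\sigma\in\mathbb C^3$ put $H_\sigma(\ell)=\sum_i\sigma_iH(\ell_i,\ell_j,\ell_k)$. Define $[M]_\sigma$ with $H_\sigma$ in place of $H$, so that
$$[(\mathfrak a_1,\mathfrak a_2,\mathfrak a_3)]_\sigma=\sum_i\sigma_i[\mathfrak a_i,\mathfrak a_j,\mathfrak a_k].$$

Fix $\alpha\in\Pi\cap(K^\times)^3$. The linear form $\ell_0=\alpha_k\ell_j-\alpha_j\ell_k$ on $\Pi$ does not depend on $i$. Define automorphisms $F_i$ of $\Pi$, and associated constants, by
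$$F_i(\ell)=(\ell_0,-\alpha_k\ell_j,\alpha_j\ell_k),\qquad H_i=H(\alpha_i,\alpha_j,\alpha_k),$$
$$\sigma_0=-\sum_i\alpha_j\alpha_k\sigma_i,\qquad\sigma^{(i)}=(\sigma_0,\alpha_k^2\sigma_j,\alpha_j^2\sigma_k).$$

**Lemma 4.** Let $\mathfrak b_0=\{\lambda\in K:\lambda\alpha\in M\}$ and $\mathfrak b_i=\{\ell_k:\ell\in M,\ \ell_i=0\}$. Then
$$\begin{aligned}
&[M]_\sigma-\sum_i|\alpha_j\alpha_k|^2[F_iM]_{\sigma^{(i)}}\\
&\quad=\Psi(\mathfrak b_0)\sum_i\sigma_iH_i+\sum_i\Psi(\mathfrak b_i)|\alpha_j\alpha_k|^2\big(\sigma_0H_i+\alpha_k^2\sigma_jH_k+\alpha_j^2\sigma_kH_j\big).
\end{aligned}$$

*Proof.* Suppose first that $\ell_0\ell_1\ell_2\ell_3\ne0$, and put $z_i=\alpha_i/(\ell_0\ell_i)$. Then
$$z_k-z_j=\frac1{\ell_j\ell_k},\qquad z_j\wedge z_k=|\alpha_j\alpha_k|^2A(F_i\ell).$$
Expanding $A(\ell)=(z_3-z_2)\wedge(z_1-z_3)$ gives
$$A(\ell)=\sum_i|\alpha_j\alpha_k|^2A(F_i\ell).$$

There is a unique homogeneous second-order holomorphic differential operator $\mathcal D$ on $\Pi$, with constant coefficients, such that $\mathcal D(\ell_i^2)=2\sigma_i$ for $i=1,2,3$. By (2) and cyclic symmetry, $\mathcal DA=H_\sigma$. Since $\ell_0^2=-\sum_i\alpha_j\alpha_k\ell_i^2$, we also have $\mathcal D(\ell_0^2)=2\sigma_0$. Hence $\mathcal D(A\circ F_i)=H_{\sigma^{(i)}}\circ F_i$. It follows that
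$$H_\sigma(\ell)-\sum_i|\alpha_j\alpha_k|^2H_{\sigma^{(i)}}(F_i\ell)$$
vanishes off the four lines $\ell_0=0,\dots,\ell_3=0$.

On each of these lines only one term survives. On $\ell_0=0$ we have $\ell=\lambda\alpha$, and the first term survives. On $\ell_i=0$ we have $F_i\ell=\ell_k\cdot(\alpha_i,\alpha_k,\alpha_j)$, and the term with index $i$ survives. Now sum over $\mathfrak nM$, and use homogeneity, antisymmetry and (9). ∎

### Eight instances

We use four triples $\alpha$. The values $H_i$ come from (2).

| | $\alpha$ | $H_1$ | $H_2$ | $H_3$ |
|---|---|---|---|---|
| I | $(-3,1+\bar\omega,1+\omega)$ | $-\frac{5\rho}{1944}$ | $\frac{13+\rho}{1296}$ | $\frac{-13+\rho}{1296}$ |
| II | $(-2,1,1)$ | $0$ | $-\frac34$ | $\frac34$ |
| III | $(-1,\omega,\bar\omega)$ | $\frac{5\rho}{64}$ | $\frac{27-7\rho}{256}$ | $\frac{-27-7\rho}{256}$ |
| IV | $(1,2,-3)$ | $-\frac5{36}$ | $\frac1{18}$ | $-\frac1{108}$ |

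The lattices are as follows.

| Row | $\alpha$ | $M$ | $F_1M$ | $F_2M$ | $F_3M$ | $\mathfrak b_0,\dots,\mathfrak b_3$ |
|---|---|---|---|---|---|---|
| 1 | I | $(1,1,1)$ | $q(1,r,p)$ | $q(1,q,r)$ | $q(1,p,q)$ | $q^{-1},1,1,1$ |
| 2 | I | $(q,p,r)$ | $pqr(q,1,1)$ | $q^2r(p,1,1)$ | $q^2p(r,1,1)$ | $q^{-1},pr,qr,pq$ |
| 3 | II | $(pq,1,1)$ | $(p,1,1)^*$ | $p(1,r,q)$ | $p(1,q,r)$ | $q,1,pq,pq$ |
| 4 | III | $(1,p,r)^*$ | $pr(q,r,p)$ | $r(pq,1,r)$ | $p(qr,p,1)$ | $1,pqr,qr,pq$ |
| 5 | III | $(1,p,r)$ | $pr(1,r,p)$ | $r(p,1,r)$ | $p(r,p,1)$ | $1,pr,r,p$ |
| 6 | IV | $(1,p,q)$ | $pq(1,q,r)$ | $q(p,1,q)$ | $p(q,r,1)$ | $1,pq,q,p$ |

The factorisations in §4 and the three expressions for $\ell_0$ show that each $F_iM$ is contained in the listed lattice. Equality follows by comparing covolumes. The map $F_i$ multiplies covolume by $|\alpha_j\alpha_k|^2$. For pairwise coprime integral ideals, $(\mathfrak a,\mathfrak b,\mathfrak c)$ has index $N(\mathfrak{abc})$ in $(1,1,1)$. Each star in the table multiplies the index by 3.

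Put $Y=3(a-\bar a)-2u$, which is purely imaginary. Lemma 4 gives the following exact equations.

| | Row | $\sigma$ | Equation |
|---|---|---|---|
| (R1) | 1 | $(1,0,0)$ | $3(\bar\omega\bar b-\omega b)-2Y=\frac{5+122s}{144}\rho$ |
| (R2) | 1 | $(0,1,0)$ | $2\bar\omega v-(1+\omega)Y-9c=\frac{13+6s+(1-90s)\rho}{96}$ |
| (R3) | 2 | $(1,0,0)$ | $w-\frac s{18}(x-\bar x)=\frac{11-40s}{576}\rho$ |
| (R4) | 2 | $(0,1,0)$ | $e_1-\frac{s\omega}{48}(3d-2x)=\frac{4+13s}{48}+\frac{35-36s}{1728}\rho$ |
| (R5) | 3 | $(0,0,1)$ | $X-x^*+s\bar\omega\bar b=\frac{s-27}{36}$ |
| (R6) | 4 | $(1,0,0)$ | $u^*-w+s(\omega\bar e_3-\bar\omega e_3)=\frac{5(27-s)}{1728}\rho$ |
| (R7) | 5 | $(0,\omega,0)$ | $u+\omega\bar v-\bar\omega v=\frac5{32}\rho$, if $s=-1$ |
| (R8) | 6 | $(0,1,0)$ | $\bar b-\frac\omega4(a+3c)=\frac{4+3\omega}{72}$, if $s=1$ |

The identity of Lemma 4 has been divided by $-2s$ in (R1), by $2s$ in (R2), and by $2$ in (R7) and (R8). It has been conjugated in (R4) and (R8).

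For example, in (R5) the vectors $\sigma^{(i)}$ are $(2,0,1)$, $(2,4,0)$ and $(2,0,0)$. The left side of Lemma 4 is
$$X-x^*-4\Psi(p)(2\bar a+4\bar b)+8\Psi(p)\bar a=X-x^*+s\bar\omega\bar b.$$
The right side is
$$\Psi(q)H_3+H_2+8\Psi(pq)(H_2+H_3)=\frac34\Big(\frac s{27}-1\Big).$$

## 6. Proof of Proposition 3

Insert (D2) into (R6), use $2\bar\omega=1-\rho$, and apply (D3). This gives
$$\rho e_3\equiv(2s+1)(\nu a-e_1)+(2s-1)w-\nu(c+X)-\Big(s+\frac19\Big)u+\frac{5(27s-1)}{1728}\rho.$$
By (D3) we also have $\rho v\equiv\nu x-u-2\bar\omega v$. Note that $s\rho\omega/8=1-s-\nu$, and that $\rho\operatorname{Re}z\equiv\rho z$ for every $z$. So (11) becomes
$$\begin{aligned}
\rho T\equiv{}&\Big(1+\frac{2s}3\Big)\big((1-s)x-u-2\bar\omega v\big)-6(\omega+s)e_1+3(2s-1)w\\
&-\Big(3s+\frac13\Big)u+6(s+1)\nu a+3(s-1)(a+c+X)+\frac{135s-5}{576}\rho.
\end{aligned}$$
Substituting (R3) and (R4) yields
$$\begin{aligned}
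\rho T\equiv{}&-\frac{6+4s}3\bar\omega v-\frac{4+11s}3u+(9s+3)a+3(s-1)(c+X)\\
&+\frac{3-5s}3x-\frac{1+s}8\,\omega(6a+3d-2x)-\frac{385+181s}{576}\rho.
\end{aligned}\tag{12}$$
Since $Y$ is purely imaginary and $Y\equiv6a-2u$, equation (R2) gives
$$2\bar\omega v+3u-9a-9c\equiv\frac{1-90s}{96}\rho.\tag{13}$$

### The case $s=-1$

Here (12) reads
$$\rho T\equiv-\tfrac23\bar\omega v+\tfrac73u-6(a+c+X)+\tfrac83x-\tfrac{17}{48}\rho.\tag{14}$$
Equations (R1), (R5) with (D2), and (R7) give respectively
$$\begin{aligned}
4u-12a-6\omega b&\equiv-\tfrac{13}{16}\rho,\\
2X+a-c-\tfrac89x+\omega b&\equiv0,\\
u-2\bar\omega v&\equiv\tfrac5{32}\rho.
\end{aligned}$$
Multiply these by $-\frac12$, $-3$ and $\frac43$, and add them to (13). The left side of the sum is exactly the nonconstant part of (14). Since $T$ is real,
$$T=\frac{13}{32}+\frac5{24}+\frac{91}{96}-\frac{17}{48}=\frac{29}{24}.$$

### The case $s=1$

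Here (12) and (13) give
$$\rho T\equiv-3a-15c-\tfrac23x-\tfrac\omega4(6a+3d-2x)+\tfrac9{16}\rho.\tag{15}$$
Put $B=a+3c$. By (R8),
$$\bar\omega\bar b=B+\frac{4-\omega}{18},\qquad b\equiv-\frac\omega4B-\frac\rho{48},\qquad\omega b\equiv-B+\frac\rho{36}.$$
Combining (R5) with (D1) and (D2) gives the exact equation
$$4a+2c-2b+\frac{7+\omega}4d-\frac{10}9x=\frac{\omega-17}{18}.$$
Reduce this equation, and its product with $\omega$, modulo $\mathbb R$:
$$4a+2c+\tfrac\omega2B+\tfrac\omega4d-\tfrac{10}9x\equiv-\tfrac1{72}\rho,\tag{16}$$
$$\omega\big(4a+2c+2d-\tfrac{10}9x\big)+2B\equiv-\tfrac7{18}\rho.\tag{17}$$

Next, (R1) gives $Y\equiv3B-\frac{151}{288}\rho$. Multiplying the exact equation (R2) by $\omega$ gives
$$8v\equiv-3Y+9\omega c-\tfrac{35}{96}\rho.$$
Also $8u\equiv24a-4Y$. Substitute these into the relation $8(u+v)\equiv(8-\omega)x$ from (D3):
$$24a-21B+9\omega c+(\omega-8)x\equiv-\tfrac{119}{36}\rho.\tag{18}$$

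Multiply (16), (17) and (18) by $-\frac34$, $-\frac9{32}$ and $\frac3{16}$, and add. The left side of the sum is exactly the nonconstant part of (15). Therefore
$$T=\frac1{96}+\frac7{64}-\frac{119}{192}+\frac9{16}=\frac1{16}.$$

This proves Proposition 3, and with it the theorem. ∎
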